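\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\divH}{\operatorname{div}_H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
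\newcommand{\cZ}{\mathcal Z}

\title[Unique Ergodicity of the Primitive Equations]{Unique Ergodicity of the Three Dimensional Primitive Equations with Degenerate White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that the three dimensional primitive equations, driven by white noise in five fixed Fourier modes, possess exactly one invariant measure. This holds for every viscosity, rotation rate, smooth deterministic force and nonzero noise amplitude. The measure has moments of all orders in $H^2$, and the law of every solution converges to it faster than any power of $1/t$. The proof rests on a new deterministic estimate: for the unforced, non-rotating equations with initial data $a$, the $L^{2+s}$-norm of the velocity is a Lyapunov functional for $0\le s\le\min\{1,c/\|a\|_{L^2}\}$. This leads to $H^2$-bounds of size $\exp(CR\log R)$, where $R$ bounds the $L^2$-norm. In contrast to bounds of size $\exp(CR^2)$, these are integrable against every Gaussian tail.
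\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Models for the large scale circulation of the ocean and the atmosphere are built on the primitive equations, in which the vertical momentum balance of the Navier-Stokes system is replaced by the hydrostatic relation. In such a model, climate means the long time statistics of the flow. It is therefore a basic question whether these statistics are determined by the forces alone, or whether they may also depend on the initial state.

We study this question for isothermal flows which are subject to a steady force and to a random force acting on a few modes. The equations read
\begin{equation}\label{eq:PE}
\begin{aligned}
\partial_t v+u\cdot\nabla v-\nu\Delta v+\omega v^\perp+\nabla_Hp&=f+\textstyle\sum_{j=1}^N\sigma_j\dot W_j&&\text{in }\Omega\times(0,\infty),\\
\partial_zp=0,\qquad \operatorname{div}u&=0&&\text{in }\Omega\times(0,\infty),\\
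v(0)&=a.
\end{aligned}
\end{equation}
The fluid occupies the layer $\Omega=G\times(-h,0)$ over the torus $G=(\R/2\pi\Z)^2$, with coordinates $x=(x_1,x_2)$ and $z$. Its velocity is $u=(v,w)$, with horizontal part $v=(v_1,v_2)$, and $v^\perp=(-v_2,v_1)$. Further, $p$ is the pressure, $\nabla_H$ the gradient in $x$, $\nu>0$ the viscosity and $\omega\in\R$ the Coriolis parameter. The fields $f,\sigma_1,\dots,\sigma_N$ are smooth and independent of time, and $W_1,\dots,W_N$ are independent Brownian motions. At the top $\Gamma_u=G\times\{0\}$ and at the bottom $\Gamma_b=G\times\{-h\}$ we require
\begin{equation}\label{eq:BC}
\partial_zv=0,\qquad w=0.
\end{equation}

The mathematical theory of the deterministic system began with the global weak solutions of Lions, Temam and Wang \cite{LTW92a,LTW92b}. Cao and Titi \cite{CT07} discovered that strong solutions are global for large data in $H^1$; see also Kobelkov \cite{Kob06} and Kukavica and Ziane \cite{KZ07}. Hieber and Kashiwabara \cite{HK16} developed an $L^p$-theory, whose global part is a chain of a priori estimates leading from $L^2$ through $L^4$ to $H^2$. The repeated use of Gronwall's inequality in such chains produces iterated exponentials. Recently, Kashiwabara \cite{Kas26} obtained $H^1$-bounds with a single exponential. To our knowledge, the exponent in all bounds available so far is at least quadratic in $\|a\|_{L^2}$.

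For white noise forcing, global solutions were constructed, under various boundary conditions, by Guo and Huang \cite{GH09} and by Debussche, Glatt-Holtz, Temam and Ziane \cite{DGTZ12}. Glatt-Holtz, Kukavica, Vicol and Ziane \cite{GKVZ14} proved that invariant measures exist and have logarithmic moments in $H^2$. Uniqueness of the invariant measure was obtained for noise acting on all modes by Dong, Zhai and Zhang \cite{DZZ15}, in two dimensions by Glatt-Holtz, Mattingly and Richards \cite{GMR17}, and for \emph{bounded} random forces by Chueshov \cite{Chu14} and by Boulvard, Gao and Nersesyan \cite{BGN23}.

For the two dimensional Navier-Stokes equations, Hairer and Mattingly \cite{HM06} showed that white noise in four modes suffices for unique ergodicity, whatever the viscosity. The corresponding problem for \eqref{eq:PE} has, as far as we know, remained open, even if the finite number of forced modes is allowed to depend on all parameters; see Lin, Liu and Martinez \cite{LLM25}, who treat the limit of fast rotation. The obstacle is the size of the a priori bounds. White noise makes $\exp(\beta\|v\|_{L^2}^2)$ integrable only for small $\beta$. Hence, unless the noise is weak, a bound $\exp(C\|v\|_{L^2}^2)$ gives no control of the mean rate at which two trajectories separate.

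In this article we solve this problem. Our only structural assumption is that
\begin{equation}\label{eq:span}
\phi_1,\dots,\phi_5\in\operatorname{span}\{\sigma_1,\dots,\sigma_N\},
\end{equation}
where
\begin{gather*}
\phi_1=(0,1)\cos x_1,\qquad \phi_2=(0,1)\sin x_1,\\
\phi_3=(-1,1)\cos(x_1+x_2),\qquad \phi_4=(-1,1)\sin(x_1+x_2),\qquad \phi_5=(1,0)\cos(\pi z/h).
\end{gather*}
Theorem \ref{thm:main} asserts that \eqref{eq:PE}--\eqref{eq:BC} then has a \emph{unique invariant measure} $\mu$, that $\mu$ has \emph{moments of every order} in $H^2$, and that
\[
\Big|\E\,\vp(v(t))-\int\vp\,d\mu\Big|\le C_{k,\vp}\,(1+\|a\|_{L^2}^2)\,t^{-k},\qquad t\ge1,\ k\in\N,
\]
for all bounded Lipschitz functions $\vp$ on $L^2$. There is no condition on the size of $\nu$, $\omega$, $f$ or the $\sigma_j$.

The proof has a deterministic and a probabilistic part. The deterministic part starts from the fact that the pressure does no work against $v$. We show in Section \ref{sec3} that its work against $|v|^sv$ is at most $Cs\|v\|_{L^2}$ times the corresponding dissipation. For solutions whose $L^2$-norm is bounded by $R$, this controls the $L^{2+s}$-norm with $s\sim1/R$ without Gronwall's inequality. That norm is subcritical for the horizontal scaling, and so all further estimates are polynomial, of degree $O(1/s)$. The outcome is Theorem \ref{thm:apriori}. In the absence of forces it yields
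\begin{equation}\label{eq:unforced}
\sup_{t\ge0}\|v(t)\|_{H^2}\le e^{CR\log R}\,(1+\|a\|_{H^2})^C,\qquad R=2+\|a\|_{L^2}.
\end{equation}
Multipliers $|v|^{q-2}v$ with larger $q$ were used in \cite{Kob06,KZ07,CLT16}, and the passage through an $L^q$-bound for $\partial_zv$ follows \cite{HK16}. The gain of a factor $s$ is in the spirit of the stability of the Hodge decomposition due to Iwaniec and Sbordone \cite{IS94}.

In the stochastic setting, our bound gives all moments of the \emph{logarithm} of the derivative of the flow. It gives no moments of the derivative itself, which are used in \cite{HM06}. We therefore construct in Section \ref{sec6} a coupling under which the logarithm of the distance between two solutions has a negative drift. This requires only qualitative information on the propagation of the noise, which is provided in Section \ref{sec5}. There we use the quadratic variation argument of Mattingly and Pardoux \cite{MP06}, and the control method of Agrachev and Sarychev \cite{AS05} in the scaling form of \cite{GHM18,BGN23}. The idea of contracting nearby solutions by an approximate right inverse of the linearized control map is taken from Kuksin, Nersesyan and Shirikyan \cite{KNS20}, who consider bounded noise.

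Finally, let us point out what is not proved here. We do not obtain an exponential rate of mixing, and we do not know whether \eqref{eq:unforced} is optimal. Moreover, we use the stress-free conditions \eqref{eq:BC} of \cite{CT07,CLT16}. The no-slip bottom of \cite{KZ07,HK16} adds a viscous term to the pressure and is not treated.

\section{Preliminaries}\label{sec2}

We write $\bar g=\frac1h\int_{-h}^0g\,dz$ for the vertical mean, $\|\cdot\|_q$ for the norm of $L^q(\Omega)$ or $L^q(G)$, and $(\cdot,\cdot)$ for the scalar product of $L^2(\Omega)$. Let
\[
H=\Big\{v\in L^2(\Omega)^2:\ \divH\bar v=0,\ \int_\Omega v=0\Big\}.
\]
For $m\ge0$, let $V^m$ consist of those $v\in H$ whose even, $2h$-periodic extension in $z$ is of class $H^m$. Sobolev norms are those of this extension. We put $V^\infty=\bigcap_mV^m$ and $V^{-1}=(V^1)^*$, and we assume throughout that $f,\sigma_1,\dots,\sigma_N\in V^\infty$. Up to the end of Section \ref{sec4}, constants $C$ depend only on $h,\nu,\omega$. Afterwards they may also depend on $f$ and the $\sigma_j$.

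The vertical velocity is $w(v)=\int_z^0\divH v\,dz'$, and we set $u(v)=(v,w(v))$. With the hydrostatic Helmholtz projection $Pg=g-\nabla_H\Delta_H^{-1}\divH\bar g$ we define
\[
Lv=-\nu\Delta v+\omega Pv^\perp,\qquad B(v,e)=P\big(u(v)\cdot\nabla e\big),\qquad Q(v,e)=B(v,e)+B(e,v).
\]
Then $(B(v,e),e)=0$ and $(Lv,v)=\nu\|\nabla v\|_2^2$. The map $v\mapsto u(v)$ loses one derivative, and $H^{7/4}$ embeds into $L^\infty\cap W^{1,4}$. Therefore
\begin{equation}\label{eq:bil}
\|B(v,e)\|_{H^1}\le C\|v\|_{H^{11/4}}\|e\|_{H^2},\qquad
\|B(v,e)\|_2+\|B(e,v)\|_2\le C\|v\|_{H^{11/4}}\|\nabla e\|_2.
\end{equation}

We solve \eqref{eq:PE} path by path. Let $\zeta\in C([0,T];V^6)$ with $\zeta(0)=0$, and put $|\zeta|_T=\sup_{t\le T}\|\zeta(t)\|_{H^6}$. A \emph{solution} with data $a\in V^2$ is a function
\[
v\in E_T:=C([0,T];V^2)\cap L^2(0,T;V^3)
\]
satisfying
\begin{equation}\label{eq:path}
v(t)+\int_0^t\big(Lv+B(v,v)\big)\,dt'=a+\zeta(t).
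\end{equation}
System \eqref{eq:PE}--\eqref{eq:BC} corresponds to $\zeta(t)=tf+\sigma W(t)$, where $\sigma W=\sum_j\sigma_jW_j$. The function $y=v-\zeta$ belongs to $E_T\cap H^1(0,T;V^1)$ and solves
\begin{equation}\label{eq:y}
\partial_ty-\nu\Delta y+B(y,y)=g,\qquad g:=-L\zeta-\omega Py^\perp-Q(y,\zeta)-B(\zeta,\zeta).
\end{equation}
Testing with $y$, we obtain the energy inequality
\begin{equation}\label{eq:energy}
\partial_t\|y\|_2^2+\nu\|\nabla y\|_2^2\le C|\zeta|_T^2\big(1+|\zeta|_T^2+\|y\|_2^2\big).
\end{equation}

By interpolation, $E_T\subset L^{8/3}(0,T;H^{11/4})$. Hence \eqref{eq:bil} gives
\[
\|B(v,e)\|_{L^2(0,T;H^1)}\le CT^{1/8}\|v\|_{E_T}\|e\|_{E_T}.
\]
The contraction principle thus yields a unique local solution, which can be continued as long as its $H^2$-norm stays bounded.

We shall need the linearized equation
\begin{equation}\label{eq:lin}
\partial_t\delta+L\delta+Q(m,\delta)=F,\qquad\delta(0)=\delta_0.
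\end{equation}
With a sufficiently large constant $C_1$, set $K_T(m)=C_1\int_0^T\|m\|_{H^{11/4}}^2\,dt$.

\begin{lemma}\label{lem:lin}
Let $m\in E_T$, $\delta_0\in H$ and $F\in L^1(0,T;H)$.

\noindent a) Equation \eqref{eq:lin} has a unique solution in $C([0,T];H)\cap L^2(0,T;V^1)$. Its norm in this space is at most $Ce^{K_T(m)}(\|\delta_0\|_2+\|F\|_{L^1(0,T;H)})$.

\noindent b) The operator $(\delta_0,F)\mapsto\delta(T)\in H$ depends continuously, in operator norm, on $m$ with respect to the norm of $L^2(0,T;H^{11/4})$. For $F=0$ it is a compact operator on $H$.

\noindent c) Let $v,v'\in E_T$, and let $\delta=v'-v$ satisfy $\partial_t\delta+L\delta+B(v',v')-B(v,v)=F$. Then
\[
\sup_{t\le T}\|\delta(t)\|_2\le e^{K_T(v)}\big(\|\delta(0)\|_2+\|F\|_{L^1(0,T;H)}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:bil} and Young's inequality,
\[
\partial_t\|\delta\|_2^2+\nu\|\nabla\delta\|_2^2\le2C_1\|m\|_{H^{11/4}}^2\|\delta\|_2^2+2\|F\|_2\|\delta\|_2.
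\]
Together with Galerkin's method this gives a). In the situation of c), the same inequality holds with $m=v$, because $(B(v',v')-B(v,v),\delta)=(B(\delta,v),\delta)$.

The difference of the solutions $\delta,\tilde\delta$ belonging to $m,\tilde m$ solves \eqref{eq:lin} with zero data and force $Q(\tilde m-m,\tilde\delta)$. Its norm in $L^1(0,T;H)$ is at most $C\|\tilde m-m\|_{L^2(H^{11/4})}\|\tilde\delta\|_{L^2(V^1)}$, which proves the continuity in b). Finally, $Q(m,\delta)\in L^{8/7}(0,T;H)$, and the heat semigroup maps $H$ to $V^{1/8}$ with norm at most $Ct^{-1/16}$. For $F=0$, Duhamel's formula therefore shows that $\delta_0\mapsto\delta(T)$ is bounded from $H$ to $V^{1/8}$.
\end{proof}

\section{A Lyapunov functional}\label{sec3}

For $0\le s\le2$ and $y\in H^2(\Omega)^2$ let
\[
D_s(y)=\int_\Omega|y|^s|\nabla y|^2.
\]
If $y$ or $\partial_zy$ vanishes on $\Gamma_u\cup\Gamma_b$, then $-(\Delta y,|y|^sy)\ge D_s(y)$.

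\begin{lemma}\label{lem:poinc}
Assume that $y$ has mean zero or vanishes on $\Gamma_u$. Then $\big\||y|^{1+s/2}\big\|_{H^1(\Omega)}^2\le CD_s(y)$, with $C$ independent of $s\in[0,2]$.
\end{lemma}

\begin{proof}
The field $Y=|y|^{s/2}y$ satisfies $\|\nabla Y\|_2^2\le4D_s(y)$. If it vanishes on $\Gamma_u$, we apply Poincar\'e's inequality. If $y$ has mean zero, we use Jensen's inequality and the elementary bound $|y(X)-y(X')|^{2+s}\le C|Y(X)-Y(X')|^2$. They give
\[
\int_\Omega|y|^{2+s}\le C\int_\Omega\int_\Omega|Y(X)-Y(X')|^2\,dX\,dX'\le C\|\nabla Y\|_2^2.\qedhere
\]
\end{proof}

For $y\in V^2$ we have $B(y,y)=u(y)\cdot\nabla y+\nabla_Hp$, where $p$ is the mean free solution of
\[
-\Delta_Hp=\sum_{i,j=1}^2\partial_i\partial_j\,\overline{y_iy_j}\quad\text{in }G.
\]
The transport term is orthogonal to $|y|^sy$. Hence
\begin{equation}\label{eq:work}
(B(y,y),|y|^sy)=h\int_G\nabla_Hp\cdot\overline{|y|^sy}.
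\end{equation}
By the Calder\'on-Zygmund inequality we have, uniformly in $q\in[4/3,5/2]$,
\begin{equation}\label{eq:CZ}
\|p\|_q\le C\big\|\overline{|y|^2}\big\|_q,\qquad\|\nabla_Hp\|_q\le C\big\|\overline{|y||\nabla y|}\big\|_q.
\end{equation}

The following estimate is the basis of this article. Both the factor $s$ and the fact that only the $L^2$-norm of $y$ appears are essential.

\begin{proposition}\label{prop:key}
There is a constant $C_0$, depending only on $h$, such that
\[
\big|(B(y,y),|y|^sy)\big|\le C_0\,s\,\|y\|_2\,D_s(y),\qquad y\in V^2,\ 0<s\le1.
\]
\end{proposition}

\begin{proof}
We introduce two functions on $G$,
\[
\vr=\big(\overline{|y|^2}\big)^{1/2},\qquad d=\big(\overline{|y|^s|\nabla y|^2}\big)^{1/2}.
\]
The inequalities of Cauchy-Schwarz and Jensen in the variable $z$ give
\begin{equation}\label{eq:column}
\overline{|y||\nabla y|}\le\big(\overline{|y|^{2-s}}\big)^{1/2}d\le\vr^{1-s/2}d,
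\qquad\text{and hence}\qquad\vr^{s/2}|\nabla_H\vr|\le d.
\end{equation}
We decompose
\[
\overline{|y|^sy}=\vr^s\bar y+\overline{(|y|^s-\vr^s)y}.
\]
For $\tau\ge0$ one has $\tau|\tau^s-1|\le s(1+\tau^2)$. Indeed, $\tau^s-1\le s(\tau-1)$ for $\tau\ge1$, and $1-\tau^s\le s|\log\tau|$ for $0<\tau\le1$. Taking $\tau=|y|/\vr$ and averaging in $z$, we see that the second term of the decomposition is bounded by $2s\vr^{1+s}$.

The first term is almost solenoidal. Since $\divH\bar y=0$ and $|\bar y|\le\vr$, we have
\[
|\divH(\vr^s\bar y)|\le s\vr^s|\nabla_H\vr|\le s\vr^{s/2}d.
\]
At the zeros of $\vr$ this is justified by replacing $\vr^s$ with $(\vr+\ve)^s$ and letting $\ve\to0$. We insert the decomposition in \eqref{eq:work} and integrate by parts in the first term only. This yields
\[
\big|(B(y,y),|y|^sy)\big|\le Cs\int_G\big(|p|\,\vr^{s/2}d+|\nabla_Hp|\,\vr^{1+s}\big).
\]

Let $r=4+s$. By \eqref{eq:CZ}, \eqref{eq:column} and H\"older's inequality,
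\[
\|p\|_{r/2}\le C\|\vr\|_r^2,\qquad\|\nabla_Hp\|_{r/3}\le C\|\vr\|_r^{1-s/2}\|d\|_2.
\]
Another application of H\"older's inequality gives
\[
\big|(B(y,y),|y|^sy)\big|\le Cs\|d\|_2\|\vr\|_r^{2+s/2}=Cs\|d\|_2\|\vr^{2+s/2}\|_2.
\]
Finally, the embedding $W^{1,1}(G)\subset L^2(G)$, together with \eqref{eq:column} and Lemma \ref{lem:poinc}, shows that
\[
\|\vr^{2+s/2}\|_2\le C\int_G\vr\,\big(d+\vr^{1+s/2}\big)\le C\|y\|_2D_s(y)^{1/2}.
\]
Since $h\|d\|_2^2=D_s(y)$, the proof is complete.
\end{proof}

\begin{corollary}
Let $v$ solve \eqref{eq:path} with $\zeta=0$ and $\omega=0$. If $0\le s\le1$ and $C_0s\|a\|_2\le\nu$, then $t\mapsto\|v(t)\|_{2+s}$ is non-increasing.
\end{corollary}

\begin{proof}
Test the equation with $|v|^sv$ and use that $\|v(t)\|_2\le\|a\|_2$.
\end{proof}

\section{$H^2$-a priori bounds of sub-Gaussian growth}\label{sec4}

The aim of this section is the following estimate.

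\begin{theorem}\label{thm:apriori}
Let $0<T\le1$, let $v$ solve \eqref{eq:path} on $[0,T]$, and let
\[
R\ge2+\sup_{t\le T}\|v(t)\|_2+|\zeta|_T.
\]
a) We have $\|v\|_{E_T}\le R^{CR}(1+\|a\|_{H^2})^C$.

\noindent b) If $T=1$, then $\|v(1)\|_{H^2}\le R^{CR}$.
\end{theorem}

\begin{proof}
We estimate $y=v-\zeta$ and $\eta=\partial_zy$. From \eqref{eq:energy} we know that
\begin{equation}\label{eq:E}
\sup_{t\le T}\|y\|_2\le R,\qquad\int_0^T\|\nabla y\|_2^2\,dt\le CR^4.
\end{equation}
Since $\partial_zP=\partial_z$ and $\partial_zu(y)=(\eta,-\divH y)$, the force in \eqref{eq:y} satisfies
\begin{equation}\label{eq:g}
\begin{gathered}
\|g\|_2\le CR(R+\|\nabla y\|_2),\qquad\|\partial_zg\|_2\le CR(R+\|\nabla y\|_2+\|\nabla\eta\|_2),\\
\|g\|_{H^1}\le CR(R+\|y\|_{H^2}).
\end{gathered}
\end{equation}

We prove both assertions together, using three starting times $t_0\le t_1\le t_2$. For a), all three are zero and $A:=1+\|a\|_{H^2}$. For b), we put $A:=1$ and choose the times in the course of the proof. A quantity is called \emph{admissible} if it is bounded by $R^{CR}A^C$. Sums, products and fixed powers of admissible quantities are admissible. We subdivide the argument into six steps.

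\medskip\noindent
\emph{Step 1: Estimates for $y\in L^\infty(L^{2+s})$.}
In case b), we use \eqref{eq:E} to choose $t_0\le1/4$ with $\|y(t_0)\|_{H^1}\le CR^2$. Thus $\|y(t_0)\|_{H^1}\le R^CA$ in both cases. Put
\[
s=\min\Big\{\frac14,\frac{\nu}{2C_0R}\Big\},\qquad q=2+s.
\]
We test \eqref{eq:y} with $|y|^sy$. By Proposition \ref{prop:key}, the nonlinear term is absorbed by the dissipation. Hence
\[
\frac1q\partial_t\|y\|_q^q\le\|g\|_2\|y\|_{2+2s}^{1+s}\le\|g\|_2\|y\|_2^{1-s/2}\|y\|_6^{3s/2}\le CR\|g\|_2(1+\|\nabla y\|_2).
\]
By \eqref{eq:E} and \eqref{eq:g}, the time integral of the right hand side is at most $R^C$. At time $t_0$ we use $\|y\|_q^q\le\|y\|_2^{2-s}\|y\|_4^{2s}$. It follows that
\begin{equation}\label{eq:Lq}
\sup_{[t_0,T]}\|y\|_q^q\le R^CA^{2s}.
\end{equation}

\medskip\noindent
\emph{Step 2: Estimates for $y\in L^\infty(L^4)$.}
Let $Y=\|y\|_4^4$, $D=D_2(y)$ and $\Phi=(\overline{|y|^4})^{1/2}$. Then $h\|\Phi\|_2^2=Y$, and Lemma \ref{lem:poinc} gives
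\[
\|\Phi\|_{H^1(G)}^2+\big\||y|^2\big\|_6^2\le CD.
\]
Let $r=2q/s$, so that $1/q+1/r=1/2$ and $r\le CR$. We use the two dimensional Gagliardo-Nirenberg inequality
\[
\|\Phi\|_r\le Cr\,\|\Phi\|_2^{2/r}\|\Phi\|_{H^1(G)}^{1-2/r},
\]
in which $C$ does not depend on $r\ge2$. Since $\overline{|y|^3}\le\vr\Phi$, it follows from \eqref{eq:work} and \eqref{eq:CZ} that
\[
\big|(B(y,y),|y|^2y)\big|\le C\|\nabla_Hp\|_2\|\vr\|_q\|\Phi\|_r\le Cr\|y\|_q\,Y^{1/r}D^{1-1/r}\le\frac\nu4D+\Lambda Y.
\]
Here, by Young's inequality and \eqref{eq:Lq}, we may take
\[
\Lambda=(Cr)^r\big(R^CA^{2s}\big)^{2/s}\le R^{CR}A^4.
\]
Thus $\Lambda$ is admissible.

Instead of applying Gronwall's inequality, we absorb the term $\Lambda Y$. Interpolating $|y|^2$ between $L^1$ and $L^6$ gives $Y\le CR^{8/5}D^{3/5}$, so that
\[
\Lambda Y\le\frac\nu4D+C\Lambda^{5/2}R^4.
\]
Interpolating $|y|^2$ between $L^2$ and $L^6$ gives
\begin{equation}\label{eq:force4}
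\int_\Omega|g||y|^3\le\|g\|_2\|y\|_6^3\le C\|g\|_2Y^{3/8}D^{3/8}\le\frac\nu4D+C\|g\|_2^{8/5}Y^{3/5}.
\end{equation}
We now test \eqref{eq:y} with $|y|^2y$ and integrate in time. The result is
\[
\sup_{[t_0,T]}Y+\int_{t_0}^TD\,dt\le CY(t_0)+C\Lambda^{5/2}R^4+R^C\Big(\sup_{[t_0,T]}Y\Big)^{3/5}.
\]
Hence the left hand side is admissible.

\medskip\noindent
\emph{Step 3: Estimates for $\partial_zy\in L^\infty(L^2)$.}
The function $\eta$ vanishes on $\Gamma_u\cup\Gamma_b$ and solves
\begin{equation}\label{eq:eta}
\partial_t\eta-\nu\Delta\eta+u(y)\cdot\nabla\eta=(\divH y)\eta-\eta\cdot\nabla_Hy+\partial_zg.
\end{equation}
We test with $\eta$ and integrate by parts, so as to remove the derivatives from $y$ and $g$ on the right hand side. This yields
\[
\frac12\partial_t\|\eta\|_2^2+\nu\|\nabla\eta\|_2^2\le C\int_\Omega\big(|y||\eta|+|g|\big)|\nabla\eta|\le\frac\nu2\|\nabla\eta\|_2^2+CD+C\|g\|_2^2.
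\]
By Step 2, the quantities $\sup_{[t_0,T]}\|\eta\|_2$ and $\int_{t_0}^T\|\nabla\eta\|_2^2\,dt$ are admissible. By \eqref{eq:g}, so is $\int_{t_0}^T\|\partial_zg\|_2^2\,dt$.

\medskip\noindent
\emph{Step 4: Estimates for $\partial_zy\in L^\infty(L^4)$.}
In case b), we use Step 3 and \eqref{eq:E} to choose $t_1\in[1/4,1/2]$ such that $\|\eta(t_1)\|_{H^1}+\|y(t_1)\|_{H^1}$ is admissible. We test \eqref{eq:eta} with $|\eta|^2\eta$. After a horizontal integration by parts, the first two terms on the right hand side contribute at most
\[
C\int_\Omega|y||\eta|^3|\nabla\eta|\le C\|y\|_4\big\||\eta|^2\big\|_4D_2(\eta)^{1/2}\le C\|y\|_4\|\eta\|_2^{1/5}D_2(\eta)^{19/20}.
\]
Here we interpolated $|\eta|^2$ between $L^1$ and $L^6$ and used Lemma \ref{lem:poinc}. The last term in \eqref{eq:eta} is treated as in \eqref{eq:force4}. Thus
\[
\partial_t\|\eta\|_4^4\le C\|y\|_4^{20}\|\eta\|_2^4+C\|\partial_zg\|_2^{8/5}\big(\|\eta\|_4^4\big)^{3/5}.
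\]
Integrating as in Step 2, we find that $M:=\sup_{[t_1,T]}(\|y\|_4+\|\eta\|_4)$ is admissible.

\medskip\noindent
\emph{Step 5: Estimates for $y\in L^\infty(H^1)$.}
Since $\|w(y)\|_4\le C\|\nabla y\|_4$, we have on $[t_1,T]$
\[
\|B(y,y)\|_2\le CM\|\nabla y\|_4\le CMR^{1/8}\|y\|_{H^2}^{7/8}.
\]
Testing \eqref{eq:y} with $-\Delta y$ gives
\[
\partial_t\|\nabla y\|_2^2+\nu\|\Delta y\|_2^2\le CM^{16}R^2+C\|g\|_2^2.
\]
Hence $M_1:=M+\sup_{[t_1,T]}\|y\|_{H^1}$ and $\int_{t_1}^T\|y\|_{H^2}^2\,dt$ are admissible. By \eqref{eq:g}, so is $\int_{t_1}^T\|g\|_{H^1}^2\,dt$.

\medskip\noindent
\emph{Step 6: Estimates for $y\in L^\infty(H^2)\cap L^2(H^3)$.}
In case b), we choose $t_2\in[1/2,3/4]$ such that $\|y(t_2)\|_{H^2}$ is admissible. By the product rule,
\[
\|\nabla B(y,y)\|_2\le C\big(\|\nabla y\|_4^2+M\|\nabla^2y\|_4+\|w(y)\|_8\|\nabla\eta\|_{8/3}\big).
\]
The embeddings $H^{3/4}(\Omega)\subset L^4(\Omega)$ and $H^{3/4}(G)\subset L^8(G)$, and the Gagliardo-Nirenberg inequality, give
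\begin{gather*}
\|\nabla y\|_4+\|w(y)\|_8\le C\|y\|_{H^{7/4}}\le C\|y\|_{H^1}^{5/8}\|y\|_{H^3}^{3/8},\\
\|\nabla^2y\|_4\le C\|y\|_{H^1}^{1/8}\|y\|_{H^3}^{7/8},\qquad\|\nabla\eta\|_{8/3}\le C\|\eta\|_4^{1/2}\|y\|_{H^3}^{1/2}.
\end{gather*}
Therefore $\|\nabla B(y,y)\|_2\le CM_1^{9/8}\|y\|_{H^3}^{7/8}$, and
\[
\partial_t\|\Delta y\|_2^2+\nu\|\nabla\Delta y\|_2^2\le CM_1^{18}+C\|g\|_{H^1}^2.
\]
Integration over $[t_2,T]$ completes the proof.
\end{proof}

If $\zeta=0$, we may take $R=2+\|a\|_2$ on every time interval. Then a) for $t\le1$ and b) for $t\ge1$ give \eqref{eq:unforced}.

\begin{corollary}\label{cor:global}
The solution of \eqref{eq:path} exists on every interval on which $\zeta$ is defined. For $(a,\zeta)$ in a bounded subset of $V^2\times C([0,1];V^6)$, it is bounded in $E_1$. On such a set, it depends continuously in $C([0,1];H)\cap L^2(0,1;H^{11/4})$ on $(a,\zeta)$, with respect to the norm $\|a\|_2+|\zeta|_1$.
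\end{corollary}

\begin{proof}
By \eqref{eq:energy}, the number $R$ can be bounded in terms of $\|a\|_2$ and $|\zeta|_1$. Theorem \ref{thm:apriori}a) thus gives the first two assertions. For two solutions $v,v'$ we have
\begin{equation}\label{eq:mid}
B(v',v')-B(v,v)=Q(m,v'-v),\qquad m=\tfrac12(v+v').
\end{equation}
Hence $(v'-\zeta')-(v-\zeta)$ solves \eqref{eq:lin} with $F=-L(\zeta'-\zeta)-Q(m,\zeta'-\zeta)$. Lemma \ref{lem:lin}a) yields the continuity in $C([0,1];H)$, and interpolation with the bound in $E_1$ yields the rest.
\end{proof}

\section{Propagation of the noise}\label{sec5}

From now on we assume \eqref{eq:span}. Let $\cW$ be the space of all $W\in C([0,1];\R^N)$ with $W(0)=0$, equipped with the supremum norm and the Wiener measure $\gamma$. Let $\cH=\cW\cap H^1(0,1;\R^N)$ be the Cameron-Martin space. For $a\in V^2$ and $W\in\cW$ we set
\[
S(a,W)=v(1),
\]
where $v$ solves \eqref{eq:path} with $\zeta(t)=tf+\sigma W(t)$. We begin with an algebraic lemma.

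\begin{lemma}\label{lem:sat}
Let $\cZ\subset V^\infty$ be a linear space which contains $\phi_1,\dots,\phi_5$. Assume that $Q(\phi_i,e)\in\cZ$ for all $e\in\cZ$ and $i=1,\dots,5$. Then $\cZ$ is dense in $H$.
\end{lemma}

\begin{proof}
Since $Q$ is invariant under dilations in $z$, we may assume that $h=\pi$. We complexify $\cZ$ and extend $Q$ bilinearly. For $c\in\C^2$, $l\in\Z^2$ and integers $n\ge0$ put
\[
[c,l,n]=c\,e^{il\cdot x}\cos nz,\qquad b_l=[l^\perp,l,0].
\]
The span of $\phi_1,\dots,\phi_4$ is that of the $b_j$ with $j\in\mathcal J:=\{\pm(1,0),\pm(1,1)\}$. We show by induction on $n$ that $\cZ$ contains all fields $[c,l,n]$ which belong to the complexification of $H$.

For $n=0$ these are the multiples of the $b_l$. If $j+l\ne0$, then
\[
Q(b_j,b_l)=i\,(j^\perp\cdot l)\,\frac{|l|^2-|j|^2}{|j+l|^2}\,b_{j+l}.
\]
So we may pass from $l$ to $l+j$ whenever $j\in\mathcal J$ is neither parallel to $l$ nor of the same length. Starting from $(1,1)$, we reach $(2,1)$, then $(3,2)$, and then the whole row $l_2=2$. Adding $(1,1)$ and moving horizontally, we reach all rows $l_2\ge3$. Subtracting $(1,1)$, we reach the rest of the row $l_2=1$, and then the points $(l_1,0)$ with $l_1\ge1$. Complex conjugation gives the remaining $l\ne0$.

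Let $n\ge1$, and suppose that the claim holds for all lower levels. We have
\[
Q(\phi_5,[l^\perp,l,n-1])=il_1\,l^\perp e^{il\cdot x}\cos z\,\cos(n-1)z.
\]
Hence $[l^\perp,l,n]\in\cZ$ whenever $l_1\ne0$. Furthermore,
\begin{equation}\label{eq:move}
Q(b_j,[c,l,n])=i\,\big[(j^\perp\cdot l)c+(c\cdot j)j^\perp,\ l+j,\ n\big].
\end{equation}
The choice $j=(1,0)$, $l=(1,1)$, $c=l^\perp$ gives $[(0,1)^\perp,(2,1),n]\in\cZ$. As $[(2,1)^\perp,(2,1),n]\in\cZ$ too, all amplitudes $c$ are available at the wave vector $(2,1)$.

The map $c\mapsto(c\cdot j)j^\perp$ is nilpotent. Therefore \eqref{eq:move} acts invertibly on $c$ whenever $j$ is not parallel to $l$. Since $(1,0)$ and $(1,1)$ form a basis of $\Z^2$, such moves connect all points of $\Z^2\setminus\{0\}$. Finally, $l=-j$ in \eqref{eq:move} gives $[j^\perp,0,n]\in\cZ$ for two independent vectors $j$. This completes the induction.
\end{proof}

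For $m\in E_1$, $\delta_0\in H$ and $\theta\in\cH$, let $\delta$ solve \eqref{eq:lin} with $F=\sigma\dot\theta$. We define bounded operators $J[m]:H\to H$ and $\cA[m]:\cH\to H$ by
\[
\delta(1)=J[m]\delta_0+\cA[m]\theta.
\]

\begin{proposition}\label{prop:dense}
Let $a\in V^2$. For $\gamma$-almost every $W$, the operator $\cA[v]$ associated with the corresponding solution $v$ has dense range in $H$.
\end{proposition}

\begin{proof}
Let $t_k=k2^{-n}$, and denote by $\Delta_k$ the increment over $[t_k,t_{k+1}]$. By L\'evy's theorem on the quadratic variation, almost every $W$ satisfies
\begin{equation}\label{eq:QV}
\lim_{n\to\infty}\sum_k\chi(t_k)\,\Delta_kW_i\,\Delta_kW_j=\delta_{ij}\int_0^1\chi\,dt\qquad\text{for all }\chi\in C([0,1])\text{ and all }i,j.
\end{equation}
Fix such a path, and let $\psi_1\in H$ be orthogonal to the range of $\cA[v]$. Let $\psi$ be the solution of the adjoint problem
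\[
\partial_t(\psi,e)=(\psi,Le+Q(v,e))\quad\text{for all }e\in V^\infty,\qquad\psi(1)=\psi_1.
\]
By \eqref{eq:bil} and the energy method, $\psi$ exists and belongs to
\[
\mathcal X:=L^2(0,1;V^1)\cap H^1(0,1;V^{-1})\subset C([0,1];H).
\]
Let $\cZ$ be the space of all $e\in V^\infty$ such that $(\psi(t),e)=0$ for every $t\in[0,1]$. For $\theta\in\cH$ we have $0=(\cA[v]\theta,\psi_1)=\int_0^1(\sigma\dot\theta,\psi)\,dt$. Hence each $\sigma_j$ belongs to $\cZ$.

Let $e\in\cZ$. Since $v=y+tf+\sigma W$, the adjoint equation gives
\[
\alpha_0+\sum_{j=1}^N\alpha_jW_j=0,\qquad\alpha_0=(\psi,Le+Q(y+tf,e)),\quad\alpha_j=(\psi,Q(\sigma_j,e)).
\]
Each of $\alpha_0,\dots,\alpha_N$ is the scalar product of two elements of $\mathcal X$, and is thus absolutely continuous. Taking increments, we obtain
\[
\sum_j\alpha_j(t_k)\Delta_kW_j=-\Delta_k\alpha_0-\sum_jW_j(t_{k+1})\Delta_k\alpha_j.
\]
We square this identity, sum over $k$ and let $n\to\infty$. The right hand side tends to zero. By \eqref{eq:QV}, the left hand side tends to $\int_0^1\sum_{j\ge1}\alpha_j^2\,dt$. Thus $Q(\sigma_j,e)\in\cZ$ for all $j$. By \eqref{eq:span} and Lemma \ref{lem:sat}, $\cZ$ is dense, and so $\psi_1=0$.
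\end{proof}

The same algebra yields the approximate controllability of the nonlinear equation.

\begin{proposition}\label{prop:control}
For all $a\in V^2$, $b\in H$ and $\ve>0$ there is $W\in\cW$ with $\|S(a,W)-b\|_2<\ve$.
\end{proposition}

\begin{proof}
For $a,b\in V^3$ we write $a\rightsquigarrow b$ if the solution starting from $a$ can be steered arbitrarily close to $b$ in $H$, in arbitrarily short time, by a continuous path $W$. By Lemma \ref{lem:lin}c), a given control has almost the same effect on all data in $V^2$ which are close to $a$ in $H$. Hence controls may be concatenated, and $\rightsquigarrow$ is transitive. It follows that
\[
\cZ=\{e\in V^\infty:\ a\rightsquigarrow a+\lambda e\text{ for all }a\in V^3,\ \lambda\in\R\}
\]
is a linear space, which is closed in $V^\infty$ with respect to the norm of $H$.

Let $c\in\R^N$ and $W(t)=tc/T$. We compare the solution with the function $a+t\sigma c/T$. Lemma \ref{lem:lin}c) gives $v(T)=a+\sigma c+O(T)$ in $H$. Thus each $\sigma_j$ belongs to $\cZ$.

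We claim that $a\rightsquigarrow a-B(\xi,\xi)$ for all $\xi\in\cZ$ and $a\in V^3$. For large $\lambda$ and $0\le t\le\lambda^{-2}$ put
\[
v_\lambda(t)=\lambda\xi+a-t\lambda^2B(\xi,\xi).
\]
Then $K_{\lambda^{-2}}(v_\lambda)=O(1)$ and $\partial_tv_\lambda+Lv_\lambda+B(v_\lambda,v_\lambda)-f=O(\lambda)$ in $H$. By Lemma \ref{lem:lin}c), the solution with $W=0$ and data $a+\lambda\xi$ differs from $v_\lambda$ by $O(1/\lambda)$. At some time in $[\lambda^{-2}-\lambda^{-3},\lambda^{-2}]$, it therefore takes a value $b_\lambda\in V^3$ with
\[
b_\lambda-\lambda\xi=a-B(\xi,\xi)+O(1/\lambda)\quad\text{in }H.
\]
We precede this motion by $a\rightsquigarrow a+\lambda\xi$ and follow it by $b_\lambda\rightsquigarrow b_\lambda-\lambda\xi$. Letting $\lambda\to\infty$ proves the claim.

Now let $e\in\cZ$, $\tau\in\R$ and $\xi=n\tau\phi_i-e/n$. Since $B(\phi_i,\phi_i)=0$, we have $-B(\xi,\xi)\to\tau Q(\phi_i,e)$ as $n\to\infty$. Hence $Q(\phi_i,e)\in\cZ$. By Lemma \ref{lem:sat}, $a\rightsquigarrow b$ for all $a,b\in V^3$.

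It remains to arrange that the final time equals one. We may assume that $b\in V^3$. Choose $\ve'>0$ and $\tau\in(0,1/2)$ such that every solution with $W=0$ which starts $\ve'$-close to $b$ stays $\ve$-close to $b$ for a time $2\tau$. Starting from $a$, keep $W=0$ up to a time in $[1-2\tau,1-\tau]$ at which the solution lies in $V^3$. Then steer it $\ve'$-close to $b$ in a time less than $\tau$, and keep $W$ constant afterwards.
\end{proof}

\section{Unique ergodicity and mixing}\label{sec6}

By Corollary \ref{cor:global}, the solutions of \eqref{eq:PE}--\eqref{eq:BC} form a Markov process in $V^2$. We denote its transition semigroup by $\cP_t\vp(a)=\E\,\vp(v(t))$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $h,\nu>0$ and $\omega\in\R$. Let $f,\sigma_1,\dots,\sigma_N\in V^\infty$, and assume \eqref{eq:span}. Then $(\cP_t)$ has exactly one invariant probability measure $\mu$ on $V^2$. This measure charges every ball of $H$, and
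\[
\int\|a\|_{H^2}^k\,d\mu(a)<\infty,\qquad k\in\N.
\]
Moreover, for every $k\in\N$ there is a constant $C_k$ such that
\begin{equation}\label{eq:mix}
\Big|\cP_t\vp(a)-\int\vp\,d\mu\Big|\le C_k\,(1+\|a\|_2^2)\,t^{-k},\qquad t\ge1,\ a\in V^2,
\end{equation}
for all $\vp:H\to\R$ with $\sup|\vp|+\operatorname{Lip}\vp\le1$.
\end{theorem}

We shall couple two solutions and observe them when both visit a fixed ball of $V^2$. Between two visits their distance may grow, but Theorem \ref{thm:apriori} shows that the logarithm of the growth factor has finite mean. At each visit at which the solutions are close, Proposition \ref{prop:dense} allows us to contract the distance by an arbitrarily large prescribed factor, with probability at least about one half. The contraction therefore wins. We prepare the argument by three lemmas.

\begin{lemma}\label{lem:mom}
There is $\alpha<1$ such that for all $a\in V^2$ and $k\in\N$:

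\noindent a) $\sup_{t\ge0}\E\|v(t)\|_2^2\le\|a\|_2^2+C$.

\noindent b) The function $\mathcal V(a)=\|a\|_2^2+\log(1+\|a\|_{H^2})$ satisfies $\E\,\mathcal V(v(1))\le\alpha\|a\|_2^2+C$.

\noindent c) For $\|a\|_{H^2}\le\rho$ we have
\[
\sup_{t\ge0}\E\Big(\|v(t)\|_{H^2}+\int_t^{t+1}\|v\|_{H^3}^2\,dt'\Big)^k\le C_{k,\rho}.
\]
\end{lemma}

\begin{proof}
By It\^o's formula and Poincar\'e's inequality,
\[
d\|v\|_2^2\le(C-c\|v\|_2^2)\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\|v\|_2^2\,dt,
\]
where $\mathcal M$ is a continuous local martingale and $c>0$. Hence $\E\|v(t)\|_2^2\le e^{-ct}\|a\|_2^2+C$, which contains a).

For small $\beta>0$, the drift of $\exp(\beta\|v\|_2^2)$ is at most $C-\exp(\beta\|v\|_2^2)$. Thus $\E\exp(\beta\|v(t)\|_2^2)\le\exp(\beta\|a\|_2^2)+C$. Moreover, there is $c'>0$ such that
\[
\|v(t)\|_2^2\le\|a\|_2^2+Ct+\mathcal M_t-c'\langle\mathcal M\rangle_t,\qquad
\PP\Big(\sup_t\big(\mathcal M_t-c'\langle\mathcal M\rangle_t\big)>\lambda\Big)\le e^{-2c'\lambda}.
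\]
Define
\[
R_t=2+\sup_{t\le t'\le t+1}\|v(t')\|_2+\sup_{t\le t'\le t+1}\|\zeta(t')-\zeta(t)\|_{H^6}.
\]
Combining the above estimates with the Markov property, and decreasing $\beta$, we obtain
\begin{equation}\label{eq:gauss}
\sup_{t\ge0}\E\exp(\beta R_t^2)\le C\exp(C\|a\|_2^2).
\end{equation}
Since $R\log R=o(R^2)$, all moments of $R_t^{CR_t}$ are bounded uniformly in $t$, however small $\beta$ may be. Assertion c) now follows from the two parts of Theorem \ref{thm:apriori} and H\"older's inequality.

Finally, Theorem \ref{thm:apriori}b), estimate \eqref{eq:gauss} and Jensen's inequality give
\[
\E\log(1+\|v(1)\|_{H^2})\le C\,\E R_0^{3/2}\le C(1+\|a\|_2^2)^{3/4}.
\]
Together with the bound for $\E\|v(1)\|_2^2$ this proves b).
\end{proof}

By a \emph{coupling} we mean two sequences $v_{n+1}=S(v_n,W_n)$ and $v'_{n+1}=S(v'_n,W'_n)$, with $v_0=a$ and $v'_0=a'$, together with a filtration $(\cF_n)$. We require that $W_n$ and $W'_n$ are $\cF_{n+1}$-measurable, and that each of them has law $\gamma$ conditionally on $\cF_n$. Each sequence is then the restriction to integer times of a solution of \eqref{eq:PE}, which we denote by $v$ and $v'$, respectively. Let
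\[
\cB=\{a\in V^2:\|a\|_{H^2}\le\rho\}.
\]
This set is compact in $H$.

\begin{lemma}\label{lem:return}
If $\rho$ is large enough, the following assertions hold.

\noindent a) For every coupling, the time $\tau=\min\{n\ge1:v_n,v'_n\in\cB\}$ satisfies
\[
\PP(\tau>n)\le C(1+\|a\|_2^2+\|a'\|_2^2)\,e^{-cn},
\]
where $C,c>0$ do not depend on the coupling.

\noindent b) Let $a,a'\in\cB$, let $W_0$ and $W'_0$ be independent, and let $W'_1=W_1$. For every $\ve>0$ there is $c_\ve>0$, independent of $a$ and $a'$, such that
\[
\PP\big(v_2,v'_2\in\cB,\ \|v_2-v'_2\|_2\le\ve\big)\ge c_\ve.
\]
\end{lemma}

\begin{proof}
a) Let $X_n=\mathcal V(v_n)+\mathcal V(v'_n)$. If $v_n$ or $v'_n$ lies outside $\cB$, then $X_n\ge\log(1+\rho)\ge1$. For large $\rho$, Lemma \ref{lem:mom}b) then gives $\E(X_{n+1}|\cF_n)\le\frac{1+\alpha}2X_n$. Hence
\[
\PP(\tau>n)\le\E(X_n;\tau>n)\le\Big(\frac{1+\alpha}2\Big)^{n-1}\E X_1.
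\]

b) Let $b\in V^2$ with $\|b\|_2\le1$, and let $\|W\|_\infty\le1$. By \eqref{eq:energy} and Theorem \ref{thm:apriori}b), we have $S(b,W)\in\cB$ if $\rho$ is large. By Lemma \ref{lem:lin}c), we also have $\|S(b,W)-S(0,W)\|_2\le C\|b\|_2$. Since $\gamma(\|W\|_\infty\le1)>0$, it suffices to show that
\[
\inf_{a\in\cB}\gamma\big(\|S(a,W)\|_2<\ve'\big)>0\qquad\text{for every }\ve'>0.
\]
This follows from Proposition \ref{prop:control}, the continuity in Corollary \ref{cor:global}, the compactness of $\cB$, and the fact that $\gamma$ charges every ball of $\cW$.
\end{proof}

We fix such a $\rho$ for the rest of the article.

\begin{lemma}\label{lem:local}
For every $\ell>0$ there are $d_\ell,C_\ell>0$ with the following property. Let $a,a'\in\cB$ and $d=\|a-a'\|_2\le d_\ell$. Then one can construct, measurably in $(a,a')$, random paths $W,W'$, each of law $\gamma$, and events $\cG,\cN$ such that

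\noindent a) $\PP(\cG)\ge1/2$ and $\PP(\cN)\le C_\ell d$;

\noindent b) $\|S(a,W)-S(a',W')\|_2\le e^{-\ell}d$ on $\cG\setminus\cN$;

\noindent c) $W'=W$ outside $\cG\cup\cN$.
\end{lemma}

\begin{proof}
\emph{Step 1: Local controls.}
Fix $a_*\in\cB$ and a path $W_*$ for which Proposition \ref{prop:dense} applies, and let $v_*$ be the corresponding solution. The operator $J[v_*]$ is compact, and $\cA[v_*]$ has dense range. Hence there is an operator $\Theta:H\to\cH$ of finite rank with
\[
\|J[v_*]-\cA[v_*]\Theta\|\le\tfrac12e^{-\ell}.
\]
Let $v$ and $v'$ be the solutions belonging to $(a,W)$ and $(a',W+\Theta(a-a'))$. By \eqref{eq:mid},
\[
v'(1)-v(1)=\big(J[m]-\cA[m]\Theta\big)(a'-a),\qquad m=\tfrac12(v+v').
\]
By Corollary \ref{cor:global} and Lemma \ref{lem:lin}b), there is $r>0$ such that
\begin{equation}\label{eq:contract}
\|S(a',W+\Theta(a-a'))-S(a,W)\|_2\le e^{-\ell}\|a-a'\|_2
\end{equation}
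whenever $a,a'\in\cB$ are $r$-close to $a_*$ in $H$ and $\|W-W_*\|_\infty\le r$.

\medskip\noindent
\emph{Step 2: A random shift.}
Keep $a_*$ fixed. Since $\cW$ is separable, we can choose finitely many paths $W_*^i$, $1\le i\le I$, with operators $\Theta_i$ and radii $r_i$, such that the union $U$ of the balls of radius $r_i/2$ around $W_*^i$ satisfies $\gamma(U)\ge1/2$. Choose a Lipschitz partition of unity $\chi_0,\dots,\chi_I$ on $\cW$ such that $\chi_0=0$ on $U$ and, for $i\ge1$, $\chi_i$ is supported in the ball of radius $r_i$ around $W_*^i$.

Put $r(a_*)=\min_ir_i$. Finitely many of the balls of radius $r(a_*)/2$ around the points $a_*$ cover $\cB$. Let $d_\ell$ be the least of their radii. Given $a$ and $a'$, we work with the first of these balls that contains $a$.

Let $W$ have law $\gamma$. Given $W$, choose an index $\iota$ with $\PP(\iota=i\,|\,W)=\chi_i(W)$. Put
\[
\theta_0=0,\qquad\theta_i=\Theta_i(a-a'),\qquad\hat W=W+\theta_\iota,\qquad\cG=\{\iota\ne0\}.
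\]
Then $\PP(\cG)\ge1/2$, and \eqref{eq:contract} applies on $\cG$. By the Cameron-Martin theorem, the law of $\hat W$ has the density
\[
\kappa(X)=\sum_{i=0}^I\chi_i(X-\theta_i)\exp\Big(\int_0^1\dot\theta_i\cdot dX-\frac12\int_0^1|\dot\theta_i|^2dt\Big)
\]
with respect to $\gamma$. The $\chi_i$ are Lipschitz and sum to one, and $\|\theta_i\|_\cH\le C_\ell d$. Therefore $\|\kappa-1\|_{L^1(\gamma)}\le C_\ell d$, after enlarging $C_\ell$.

\medskip\noindent
\emph{Step 3: Correction of the law.}
Given $(W,\iota)$, we set $W'=\hat W$ with probability $\min\{1,1/\kappa(\hat W)\}$. Let $\cN$ be the complementary event. On $\cN$ we draw $W'$ from the normalization of the measure $(1-\kappa)_+\gamma$. Then $W'$ has law $\gamma$, and $\PP(\cN)=\int(\kappa-1)_+\,d\gamma\le C_\ell d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $k\in\N$ and $a,a'\in V^2$. We use two parameters $\ell>0$ and $x_*\ge\max\{1,\log(1/d_\ell)\}$, which are chosen below. The proof consists of four steps.

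\medskip\noindent
\emph{Step 1: The coupling.}
We use identical noises up to the first time $\tau_0\ge1$ at which both solutions lie in $\cB$. Suppose that $\tau_i$ has been defined, and put
\[
x_i=-\log\|v_{\tau_i}-v'_{\tau_i}\|_2\in(-\infty,\infty].
\]
If $x_i\ge x_*$, we make one step according to Lemma \ref{lem:local}, with events $\cG_i$ and $\cN_i$. We then use identical noises up to the first time $\tau_{i+1}\ge\tau_i+1$ at which both solutions lie in $\cB$. If $x_i<x_*$, we make one step with independent noises. We then use identical noises up to the first time $\tau_{i+1}\ge\tau_i+2$ at which both solutions lie in $\cB$.

Write $\E_i$ and $\PP_i$ for conditioning on $\cF_{\tau_i}$, and let
\[
\xi_i=C_1\int_{\tau_i}^{\tau_{i+1}}\|v\|_{H^3}^2\,dt.
\]
For $m\in\N$, the inequalities of Minkowski and Cauchy-Schwarz give
\[
(\E_i\xi_i^m)^{1/m}\le C_1\sum_{j\ge0}\Big(\E_i\Big(\int_{\tau_i+j}^{\tau_i+j+1}\|v\|_{H^3}^2dt\Big)^{2m}\Big)^{1/(2m)}\,\PP_i(\tau_{i+1}-\tau_i>j)^{1/(2m)}.
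\]
By Lemmas \ref{lem:mom} and \ref{lem:return}a), it follows that
\begin{equation}\label{eq:cycle}
\E_i\,\xi_i^m+\E_i(\tau_{i+1}-\tau_i)^m\le c_m,\qquad m\in\N.
\end{equation}
The constants $c_m$ depend neither on $\ell$ nor on $x_*$. We may therefore choose $\ell=2c_1+2$.

\medskip\noindent
\emph{Step 2: Drift of the logarithmic distance.}
Let $\Psi(x)=\max\{x,x_*\}^{-k}$ and $\Psi(\infty)=0$. We claim that, if $x_*$ is large, there is $c>0$ with
\begin{equation}\label{eq:drift}
\E_i\Psi(x_{i+1})\le\Psi(x_i)-c\,\Psi(x_i)^{1+1/k}.
\end{equation}
If $x_i=\infty$, the solutions coincide from time $\tau_i$ on, and there is nothing to prove.

Next, let $x=x_i\in[x_*,\infty)$. By Lemmas \ref{lem:local} and \ref{lem:lin}c), we have
\[
x_{i+1}\ge x+Z\quad\text{outside }\cN_i,\qquad\text{where }Z=\ell\,\mathbf 1_{\cG_i}-\xi_i.
\]
By \eqref{eq:cycle} and the choice of $\ell$, we have $\E_iZ\ge1$, and all moments of $Z$ are bounded. The event $\cN_i\cup\{|Z|>x/2\}$ thus has probability at most $Cx^{-k-2}$, and on it we use $\Psi\le1$. Outside this event, Taylor's formula gives
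\[
\Psi(x_{i+1})\le(x+Z)^{-k}\le x^{-k}-kZx^{-k-1}+CZ^2x^{-k-2}.
\]
We take expectations, and use the Cauchy-Schwarz inequality to estimate the missing part of $\E_iZ$. This yields
\[
\E_i\Psi(x_{i+1})\le x^{-k}-kx^{-k-1}+Cx^{-k-2},
\]
with $C$ independent of $x_*$. We now fix $x_*\ge2C$, and \eqref{eq:drift} follows in this case.

Finally, let $x_i<x_*$. Then $\Psi(x_i)$ is the maximum of $\Psi$. By Lemma \ref{lem:return}b), the probability that $x_{i+1}\ge2x_*$ is bounded below by a positive constant. Hence \eqref{eq:drift} holds in this case as well.

\medskip\noindent
\emph{Step 3: Return to the original time.}
By \eqref{eq:drift} and Jensen's inequality, the numbers $e_i=\E\Psi(x_i)\le1$ satisfy $e_{i+1}\le e_i-c\,e_i^{1+1/k}$. Thus $e_i\le Ci^{-k}$. Since $\Psi(x_i)$ is a nonnegative supermartingale, the maximal inequality gives, for $\sqrt i\ge x_*$,
\[
\PP\Big(\inf_{j\ge i}x_j<\sqrt i\Big)\le Ci^{-k/2}.
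\]
Let $n$ be large and $i=\lfloor\sqrt n\rfloor$. By Lemma \ref{lem:return}a), estimate \eqref{eq:cycle} and Lemma \ref{lem:local}a),
\begin{gather*}
\PP(\tau_i>n)\le C(1+\|a\|_2^2+\|a'\|_2^2)e^{-cn}+C(i/n)^k,\\
\PP\Big(\max_{j\le n}\xi_j>\tfrac12\sqrt i\Big)\le Cn\,i^{-k/2},\qquad
\sum_{j\le n}\PP\big(\cN_j,\ x_j\ge\sqrt i\big)\le Cn\,e^{-\sqrt i}.
\end{gather*}
Outside all these exceptional events, we have $\tau_j\le n<\tau_{j+1}$ for some $j$ with $i\le j\le n$, and
\[
\|v_n-v'_n\|_2\le e^{-x_j+\xi_j}\le e^{-\sqrt i/2}.
\]
Consequently, for $\vp$ as in the theorem,
\[
|\cP_n\vp(a)-\cP_n\vp(a')|\le C(1+\|a\|_2^2+\|a'\|_2^2)\,n^{1-k/4}.
\]
Here $k$ was arbitrary. We apply this estimate with $n=\lfloor t\rfloor$ to the states reached at the times $t-n$ and $t'-n$. The Markov property and Lemma \ref{lem:mom}a) then give, for every $k\in\N$,
\begin{equation}\label{eq:cauchy}
|\cP_t\vp(a)-\cP_{t'}\vp(a')|\le C_k(1+\|a\|_2^2+\|a'\|_2^2)\,t^{-k},\qquad t'\ge t\ge1.
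\end{equation}

\medskip\noindent
{\emph{Step 4: The invariant measure.}}
Let $\mu_t$ be the law of $v(t)$ for $a=0$. By \eqref{eq:cauchy}, the family $(\mu_t)$ is Cauchy in the bounded Lipschitz metric on the probability measures on $H$. It therefore converges weakly to a probability measure $\mu$. Taking $a'=0$ and $t'\to\infty$ in \eqref{eq:cauchy}, we obtain \eqref{eq:mix}.

The $H^2$-norm is lower semicontinuous on $H$. Hence Lemma \ref{lem:mom}c) shows that $\mu$ is carried by $V^2$ and has moments of all orders there.

For $0\le t\le1$, the bounded function $\cP_t\vp$ is continuous on every closed ball of $V^2$ with respect to the norm of $H$. These balls are compact in $H$, and the measures $\mu_{t'}$ and $\mu$ are uniformly concentrated on them. We may therefore let $t'\to\infty$ in the identity $\int\cP_t\vp\,d\mu_{t'}=\int\vp\,d\mu_{t+t'}$. This proves that $\mu$ is invariant.

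If $\mu'$ is any invariant probability measure, then \eqref{eq:mix} and dominated convergence give
\[
\int\vp\,d\mu'=\lim_{t\to\infty}\int\cP_t\vp\,d\mu'=\int\vp\,d\mu,
\]
so that $\mu'=\mu$. Finally, by Proposition \ref{prop:control} and Corollary \ref{cor:global}, every ball of $H$ is reached at time one with positive probability from every $a\in V^2$. By invariance, $\mu$ charges this ball.
\end{proof}

\begin{remark}
The right hand side of \eqref{eq:mix} involves only the $L^2$-norm of $a$. By the Markov property, the estimate therefore extends to any adapted solution with rougher data which, from some time $t_0$ on, is a solution in the sense of Section \ref{sec2} and satisfies $\E\|v(t_0)\|_2^2<\infty$.
\end{remark}

\end{document}
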